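\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{situation}[theorem]{Situation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\shE}{\mathcal E}
\newcommand{\shF}{\mathcal F}
\newcommand{\shG}{\mathcal G}
\newcommand{\shL}{\mathcal L}
\newcommand{\shM}{\mathcal M}
\newcommand{\shP}{\mathcal P}
\newcommand{\shR}{\mathcal R}
\newcommand{\shW}{\mathcal W}
\newcommand{\fou}{\mathfrak u}
\newcommand{\hb}{\bar h}
\newcommand{\rk}{\operatorname{rk}}
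\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Frobenius pull-backs on locally symmetric varieties]
{Frobenius pull-backs on locally symmetric varieties: proportionality and the optimal linear bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a Hermitian locally symmetric variety and $X$ its compact dual. We show that modulo a large prime $p$ Hirzebruch's proportionality holds asymptotically in each cohomological degree separately. This is true for all modular representations of the Levi group, with an error term which is uniform in the weight, the prime and the level. As a consequence, the optimal linear vanishing bounds for the Frobenius pull-backs of an automorphic bundle agree with those on $X$ up to an error tending to $0$ as $p\to\infty$. Unless $S$ is covered by a polydisc, we also obtain $p$-torsion of the largest possible order of magnitude in its coherent cohomology, for all large $p$.
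\end{abstract}

\maketitle

\section*{Introduction}

Let $Y$ be a projective variety of dimension $n$ in characteristic $p$, let $L$ be an ample line bundle and let $\shE$ be a vector bundle. Many questions about Frobenius powers of homogeneous ideals are questions about the groups
$$H^i(Y,F^{e*}\shE\otimes L^m),\qquad q=p^e,$$
where $F$ is the absolute Frobenius morphism. For a syzygy bundle their vanishing gives inclusion bounds for tight closure, and their dimensions give the Hilbert--Kunz function. For $1\le i\le n$ let $\nu_i(Y,\shE)$ be the infimum of the real numbers $\nu$ for which there is a $\gamma$ with
\begin{equation}\label{nu}
H^j(Y,F^{e*}\shE\otimes L^m)=0\quad\text{for all } j\ge i,\ e\ge0,\ m\ge\nu q+\gamma .
\end{equation}

Brenner \cite{Br05} posed the problem of finding such linear bounds and obtained them from minimal slopes. On a curve slopes give the complete answer. They determine the optimal coefficient, the asymptotic dimensions \cite{Br06}, and the limits of these for $p\to\infty$ \cite{Tri}. In higher dimension slopes give only estimates, and exact computations usually rest on a group action on $Y$ or on a reduction to line bundles, as in \cite{Br13}.

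We treat these questions for a class of varieties of general type in every dimension. Let $S$ be a smooth compact quotient of a bounded symmetric domain of dimension $n$. Let $G$ be the complexified group of the domain and $M$ the complexified isotropy group. A representation $V$ of $M$ defines an automorphic bundle on $S$. It also defines a homogeneous bundle on the compact dual, which we realize as $X=G/P$ for the parabolic subgroup $P$ \emph{opposite} to that of the Borel embedding. With this convention the tangent bundle of $S$ corresponds to the cotangent bundle of $X$, and one character $L$ gives the ample bundles $\omega_S$ and $\omega_X^{-1}$. Let $c$ be the ratio of their top self-intersection numbers. We write $S_K$, $X_K$ for reductions to $K=\overline{\FF}_p$, and we discard finitely many primes. Our main result is the following (Theorem \ref{main}).

\begin{theoremintro}\label{intro1}
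There is a constant $C$, depending only on $S$, with the following property. Let $V$ be a representation of $M$ over $K$ whose weights have norm at most $k\ge1$, and let $S'\to S_K$ be a finite \'etale cover of degree $d$. Then for every $i$
$$\Big|\frac{h^i(S',V)}{d}-c\,h^i(X_K,V)\Big|\le C\dim V\Big(k^{n-1}+\frac{k^n}{p}\Big).$$
\end{theoremintro}

The natural order of magnitude of the two terms on the left is $k^n\dim V$. No relation between $k$ and $p$ is required, so the theorem covers Frobenius twists, induced modules and simple modules of arbitrary weight. It also holds for toroidal compactifications of arithmetic quotients, such as Siegel modular varieties. For the linear bounds we prove the following (Theorem \ref{linear}).

\begin{theoremintro}\label{intro2}
For $V$ as in Theorem \ref{intro1} and $1\le i\le n$ we have
$$-Ck\Big(\frac{\dim V}{p}\Big)^{1/n}\le\nu_i(S_K,V)-\nu_i(X_K,V)\le\frac{Ck}{p}.$$
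\end{theoremintro}

For a ball quotient, for instance, the first cohomology of the Frobenius pull-backs of the tangent bundle has asymptotically $c$ times the Hilbert function of $K[x_0,\ldots,x_n]/(x_0^q,\ldots,x_n^q)$ (Example \ref{ball}).

The Borel--Weil--Bott theorem fails on $X_K$, and Theorem \ref{intro1} transports this failure to $S_K$. This gives the next result (Theorem \ref{torsion} and Corollary \ref{bigtorsion}), where $\ell$ is the number of positive roots of $G$.

\begin{theoremintro}\label{intro3}
The dimensions of the $p$-torsion in the integral coherent cohomology of $S$ and of $X$ are proportional in the sense of Theorem \ref{intro1}. If the domain is not a polydisc, then for every large $p$ there is an automorphic bundle of weight at most $Cp$ whose $H^2$ has $p$-torsion of dimension at least $dp^{\ell}/C$ on every \'etale cover of degree $d$.
\end{theoremintro}

Proportionality for Chern numbers, and hence for Euler characteristics, is due to Hirzebruch \cite{Hir} and Mumford \cite{Mum}. Wedhorn and Ziegler \cite{WZ} gave a proof through characteristic $p$. In characteristic zero the individual cohomology groups for regular weights were determined by Griffiths and Schmid \cite{GS}. In characteristic $p$, Lan and Suh \cite{LS} proved vanishing and freeness theorems for $p$-small weights, and Alexandre \cite{Ale} obtained vanishing results beyond that range. Automorphic forms modulo $p$ which do not lift occur in \cite{Suh} and \cite{GK}. We know of no earlier asymptotic formula for all the individual groups in arbitrary weight. Our results concern automorphic bundles only. They do not decide whether the Hilbert--Kunz multiplicities of an arbitrary graded ring converge for $p\to\infty$ (see \cite{BLM}).

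The idea of the proof is that in characteristic $p$ the varieties $S$ and $X$ have a common generically finite cover. On this cover the Frobenius pull-back of an automorphic bundle differs from the corresponding homogeneous bundle by a modification of relative size $1/p$. For a Siegel variety the map to $X$ records the conjugate filtration of de Rham cohomology, in analogy with Scholze's Hodge--Tate period map \cite{Sch}. In general we construct it from the inverse Cartier transform of Ogus and Vologodsky \cite{OV}, in the form given by Lan, Sheng and Zuo \cite{LSZ}, and from Langer's boundedness theorem \cite{La04}.

\section{Some cohomological preliminaries}

We write $h=\sum_ih^i$. For a vector bundle $\shE$ on a projective variety $Y$ of dimension $n$ in characteristic $p$ we put
$$\hb^i(Y,\shE)=\lim_{e\to\infty}h^i(Y,F^{e*}\shE)/q^n$$
if the limit exists; compare \cite{Br13}.

Let $Z$ be a projective Cohen--Macaulay scheme of pure dimension $m$ over an algebraically closed field, with an ample line bundle $\O(1)$. We say that a vector bundle $\shE$ is \emph{confined by} $a\ge1$ if
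$$H^i(Z,\shE(j))=0\quad\text{for } i>0,\ j\ge a\quad\text{and for } i<m,\ j\le-a .$$
This property passes to extensions and direct summands. If $\Delta$ is an effective Cartier divisor and both $\shE$ and $\shE(-\Delta)$ are confined by $a$, then so is $\shE|_\Delta$, by the restriction sequence.

\begin{lemma}\label{size}
Suppose that $\O(1)$ is globally generated and that $\shE$ is confined by $a$. Then
$$h(Z,\shE(j))\le C_m\rk(\shE)\deg(Z)(a+|j|)^m$$
for all $j$, where $C_m$ depends only on $m$.
\end{lemma}

\begin{proof}
We may assume that $a$ is an integer. The case $m=0$ is clear. For $m>0$ take a general $Z_1\in|\O(1)|$. Then $\shE|_{Z_1}$ is confined by $a+1$, and
$$|h^i(Z,\shE(j))-h^i(Z,\shE(j-1))|\le h(Z_1,\shE(j)).$$
For every $i$ the number $h^i(Z,\shE(j))$ vanishes at $j=a$ or at $j=-a$. Summing from that point and using induction on $m$ gives the result.
\end{proof}

Let $\Delta$ be an effective Cartier divisor on a reduced projective scheme. We call two vector bundles \emph{$\Delta$-close} if they are identified at the generic points in such a way that $\shE(-\Delta)\subseteq\shF\subseteq\shE(\Delta)$. This relation is symmetric, and it implies that $F^{e*}\shE$ and $F^{e*}\shF$ are $q\Delta$-close.

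\begin{lemma}\label{close}
If $\shE$ and $\shF$ are $u\Delta$-close, then
$$h^i(\shF)\ge h^i(\shE)-\sum_{|j|\le u}h(\Delta,\shE(j\Delta)).$$
\end{lemma}

\begin{proof}
The composition $H^i(\shE(-u\Delta))\to H^i(\shE)\to H^i(\shE(u\Delta))$ factors through $H^i(\shF)$. The cokernel of the first map has dimension at most $\sum_{-u<j\le0}h^i(\Delta,\shE(j\Delta))$, and the kernel of the second has dimension at most $\sum_{0<j\le u}h^{i-1}(\Delta,\shE(j\Delta))$.
\end{proof}

Given finitely many algebraic data over $\CC$, we choose a model over a finitely generated subring $\Lambda\subset\CC$ which is smooth over $\ZZ$. A \emph{reduction} is the base change along a homomorphism $\Lambda\to K=\overline{\FF}_p$. By smoothness it lifts to the Witt ring $W(K)$. A statement holds for \emph{almost all} reductions if it holds for all of them after enlarging $\Lambda$. For data over a number field this excludes finitely many primes. The letter $C$, whose value may change from line to line, and the constants in $O(\cdot)$ depend only on the complex data.

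We take reductive groups in their split form over $\ZZ$ and fix a norm on weights which is invariant under the Weyl group. A finite-dimensional rational representation $V$ has \emph{size} $\le k$ if all its weights have norm $\le k$. We always assume $k\ge1$. Given a torsor on $Y$, we denote the associated bundle by $V_Y$ or just by $V$. In characteristic $p$ the bundle $F^{e*}V_Y$ is associated with the Frobenius twist $V^{[e]}$, which has size $\le kq$.

Part (3) of the next proposition adapts the discriminant argument behind uniform convergence in Hilbert--Kunz theory (\cite[Lemma 6.5]{HH}, \cite{Tuc}).

\begin{proposition}\label{uniform}
Let $Y$ be a smooth connected complex projective variety of dimension $n\ge1$, with an ample line bundle $\O(1)$ and a torsor under a connected reductive group. For almost all reductions, all finite \'etale covers $Y'\to Y_K$ of degree $d$ and all representations $V$ over $K$ of size $\le k$, the following hold.
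\begin{enumerate}
\item The bundle $V$ on $Y'$ is confined by $Ck$.
\item $h(Y',V)\le Cd\,k^n\dim V$.
\item $\hb^i(Y',V)$ exists and $|h^i(Y',V)-\hb^i(Y',V)|\le Cd\,k^{n-1}\dim V$.
\item If $g:\widetilde Y\to Y_K$ is a generically finite surjective morphism of projective varieties, then $\hb^i(\widetilde Y,g^*V)=\deg(g)\,\hb^i(Y_K,V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed the full flag bundle of the torsor in a projective space. Containing a given variety of positive dimension imposes more than $n$ conditions on hypersurfaces of degree $>n$. So a general such hypersurface contains no positive-dimensional component of a fiber over $Y$. Cutting repeatedly and using Bertini's theorem, we find a smooth connected variety $Y_1$ with a finite flat morphism $f:Y_1\to Y$ over which the torsor reduces to a Borel subgroup. We call $Y_1$ a \emph{splitting cover} and include it in the model.

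The bundle $f^*V$ is filtered by line bundles $\shL_\mu$, where $\mu$ runs through the weights of $V$. As $\mu\mapsto\shL_\mu$ is additive,
\begin{equation}\label{ample}
\shL_\mu(j)\ \text{ and }\ \shL_\mu(j)\otimes\omega_{Y_1}^{-1}\ \text{ are ample for }|\mu|\le k,\ j\ge Ck .
\end{equation}
This follows from the ampleness of finitely many line bundles, so it persists in almost all reductions. We may assume $p>\max(n,\deg f)$.

(1) The scheme $Y_{1,K}\times_{Y_K}Y'$ is \'etale over $Y_{1,K}$ and therefore lifts to $W_2(K)$. Hence Kodaira vanishing holds on it \cite[Corollaire 2.8]{DI}, and by \eqref{ample} the $\shL_\mu$ are confined by $Ck$ there. The trace makes $V$ a direct summand of $f_*f^*V$, which gives (1).

From now on we replace $\O(1)$ by a very ample multiple. Then (2) follows from (1) and Lemma \ref{size}.

(3) Fix a finite linear projection $\pi:Y\to\PP^n$. Choose homogeneous sections $r_1,\ldots,r_s$ on $Y$ which are generically a basis over $\PP^n$, and let $\delta=\det(\operatorname{Tr}(r_ar_b))$. This form is nonzero in almost all reductions. Let $A\subseteq R$ be the ring extension given by $\pi$ over a standard chart of $\PP^n_K$. It is generically separable, so the $r_a$ are also generically a basis of $R^{1/q}$ over $A^{1/q}$, with the same discriminant. Thus $\delta R^{1/q}\subseteq\sum_aA^{1/q}r_a$, and $\delta$ annihilates the cokernel of the inclusion $\pi^*F^e_*\O_{\PP^n}\subseteq F^e_*\O_{Y_K}$.

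The bundle $F^e_*\O_{\PP^n}$ is a sum of $q^n$ line bundles $\O(-a)$ with $0\le a\le n$. Therefore $F^e_*\O$ and $\O^{q^n}$ are $\Delta$-close on $Y_K$, where $\Delta$ is the divisor of $x_0^n\delta$. The same holds on $Y'$, since $F^e_*\O$ commutes with \'etale base change.

We apply Lemma \ref{close} in both directions to $V^{q^n}$ and $V\otimes F^e_*\O_{Y'}=F^e_*F^{e*}V$. The error terms are
$$q^nh(\Delta,V(j\Delta))\quad\text{and}\quad h(q\Delta,(F^{e*}V)(jq\Delta)),\qquad|j|\le1 .$$
The bundles occurring here are confined by $Ck$ and by $Ckq$, and the degrees of $\Delta$ and $q\Delta$ on $Y'$ are at most $Cd$ and $Cdq$. Lemma \ref{size} gives
$$|h^i(Y',V)-h^i(Y',F^{e*}V)/q^n|\le Cd\,k^{n-1}\dim V$$
for all $e$. Applied to the Frobenius twists of $V$, this shows that the sequence $h^i(Y',F^{e*}V)/q^n$ is Cauchy. Now (3) follows.

(4) Let $\shF$ be a coherent sheaf on $Y_K$ whose support has dimension $<n$. Then $\shF\otimes F^{e*}V$ is a summand of the direct image of a sheaf filtered by the $f^*\shF\otimes\shL_\mu^q$. Hence $h(\shF\otimes F^{e*}V)=o(q^n)$ by \cite[VI.2.15]{Kol}. This applies to $R^jg_*\O_{\widetilde Y}$ for $j>0$. For large $a$ the sheaf $\O(-a)^{\deg g}$ embeds in both $g_*\O_{\widetilde Y}$ and $\O^{\deg g}$, and it applies to the two cokernels as well. The Leray spectral sequence now gives (4).
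\end{proof}

\section{A period map in positive characteristic}

For the rest of the paper we work in the following setting.

\begin{situation}\label{situation}
Let $G$ be a connected semisimple complex group and let $P=M\ltimes U$ be a parabolic subgroup with commutative unipotent radical $U$. Let $\fou$ be the Lie algebra of $U$, let $n=\dim\fou\ge1$ and let $L$ be the character $\det\fou^\vee$ of $M$. The variety $X=G/P$ carries the $M$-torsor $G/U$, and $L_X=\omega_X^{-1}$ is very ample.

Let $S$ be a smooth connected complex projective variety of dimension $n$, with a very ample line bundle $\O(1)$ and a possibly empty simple normal crossing divisor $D$. Let $\shM$ be an $M$-torsor on $S$ and let
$$\theta:T_S(-\log D)\longrightarrow\fou_S$$
be a homomorphism. Fix a faithful representation $E$ of $G$. Through $\theta$ the sheaf $T_S(-\log D)$ acts on $E_S$. We suppose that
\begin{enumerate}
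\item[(a)] the rational Chern classes of $E_S$ vanish;
\item[(b)] every $\theta$-stable subsheaf of $E_S$ has degree $\le0$;
\item[(c)] the ratio of intersection numbers $c=(L_S^n)/(L_X^n)$ is positive.
\end{enumerate}
\end{situation}

\begin{example}\label{shimura}
Let $S$ be the quotient of a bounded symmetric domain by a cocompact lattice acting freely. Let $\shM$ be the complexified isotropy bundle and choose $P$ so that $T_S=\fou_S$. Take for $\theta$ the identity. The local system defined by $E$ underlies a polarized complex variation of Hodge structure with Higgs bundle $(E_S,\theta)$. This gives (a), and (b) follows from \cite{Sim} by restricting to a general complete intersection curve. Finally $L_S=\omega_S$ is ample.

We may also take for $(S,D)$ a smooth projective toroidal compactification, with simple normal crossing boundary, of the quotient by a neat arithmetic group. Here $\shM$ is given by the canonical extensions of the automorphic bundles. The isomorphism $T_S(-\log D)\cong\fou_S$ and (c) are in \cite[\S3]{Mum}. The bundle $E_S$ is the graded bundle of the Deligne extension of the variation \cite[\S4]{Har}, whose local monodromy is unipotent. Thus (a) follows from \cite[Appendix B]{EV} and (b) follows as before.
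\end{example}

\begin{proposition}\label{period}
Assume Situation \ref{situation}. For almost all reductions there is a $P$-torsor $\shP$ on $S_K$ with $\shP/U=F^*\shM$ such that the $G$-torsor $\shG=\shP\times^PG$ has the following properties.
\begin{enumerate}
\item There are a divisor $\Delta\in|\O(b)|$ with $1\le b\le C$, a generically finite surjective morphism $g:Y\to S_K$ of projective varieties, and a trivialization of $g^*\shG$ at the generic point of $Y$ under which $g^*E_\shG$ and $E\otimes\O_Y$ are $g^*\Delta$-close.
\item For every representation $N$ of $G$ over $K$ of size $\le k$, the bundle $N_\shG$ is confined by $Ck$, with respect to any ample line bundle on $S$ fixed in advance.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $p>\dim E$ and that the exponential is an $M$-equivariant isomorphism $\fou\to U$ over $\Lambda$, given on $E$ by the usual finite series. Condition (b) holds in almost all reductions. Indeed, by Grothendieck's lemma the saturated subsheaves of positive degree in the fibers have only finitely many Hilbert polynomials. Stability under $\theta$ is a closed condition on the corresponding projective Quot schemes. So the bad locus in $\Spec\Lambda$ is closed, and it misses the generic point.

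\emph{The torsor.} Lift $(S_K,D)$ to $W_2(K)$ and choose logarithmic liftings of Frobenius on the members of an affine cover. As in \cite[\S2, \S4.2]{DI} they give homomorphisms
$$\zeta_\alpha:F^*\Omega(\log D)\to\Omega(\log D)$$
and a cocycle $h_{\alpha\beta}$ with values in $F^*T(-\log D)$, such that $\zeta_\alpha-\zeta_\beta=dh_{\alpha\beta}$. Glue the restrictions of $F^*\shM\times^MP$ along the cocycle $\exp((F^*\theta)(h_{\alpha\beta}))$, which takes values in the twisted form of $U$. This defines $\shP$, and $\shP/U=F^*\shM$.

The bundle $\shW=E_\shG$ is the inverse Cartier transform of $(E_S,\theta)$. By the computation in \cite[\S2.2]{LSZ}, the local connections $\nabla^{\rm can}+\zeta_\alpha(F^*\theta)$ glue to a logarithmic connection $\nabla$ on $\shW$. Away from $D$ its $p$-curvature is $F^*\theta$ up to sign.

Grade $E$ by a cocharacter with centralizer $M$ so that $\fou$ acts with degree one. Then $\shW$ has a $\nabla$-stable filtration whose graded bundle is $F^*E_S$ with its canonical connection. By (a) and Riemann--Roch, $\shW$ has the Hilbert polynomial of $E\otimes\O$.

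\emph{The maximal slope.} This step follows Langer \cite{La15}. Let $\shW'\subseteq\shW$ be stable under $\nabla$. Its graded sheaf in $F^*E_S$ is stable under $\nabla^{\rm can}$. It is generically stable under $F^*\theta$, because $\shW'$ is stable under the $p$-curvature. By Cartier descent it agrees generically with $F^*\shE'$ for a saturated $\theta$-stable subsheaf $\shE'\subseteq E_S$. Since $F$ is flat, $F^*\shE'$ is saturated. Hence $\deg\shW'\le p\deg\shE'\le0$.

Fix $a>0$ such that $\Omega(\log D)$ embeds in a sum of copies of $\O(a)$. Let $\shW'$ be the first term of the Harder--Narasimhan filtration of $\shW$ after which the slope drops by more than $a\deg S$. If there is no such term, put $\shW'=\shW$. The linear map $\shW'\to(\shW/\shW')\otimes\Omega(\log D)$ induced by $\nabla$ vanishes by comparison of slopes. So $\mu(\shW')\le0$, and therefore
$$\mu_{\max}(\shW)\le a\deg S\cdot\dim E .$$

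\emph{Boundedness.} Langer's theorem \cite[Theorems 4.2 and 4.4]{La04} states that the torsion-free sheaves on the geometric fibers of a smooth projective family over $\Lambda$, with fixed Hilbert polynomial and bounded maximal slope, form a bounded family. So the bundles $\shW$ for all reductions belong to one family of finite type over $\Lambda$.

As $G$ is reductive, $GL(E)/G$ is a closed orbit in a representation of $GL(E)$, and we may assume this over $\Lambda$. A $G$-structure on $\shW$ is therefore a section of an associated vector bundle subject to closed conditions. Hence there are a $\Lambda$-scheme $T$ of finite type and a $G$-torsor on $S\times_\Lambda T$ which has each of our torsors $\shG$ as a fiber over a $K$-point.

We finish by noetherian induction on $T$. Let $T_0$ be an irreducible closed subset. If its generic point has positive characteristic, we invert that prime in $\Lambda$. Otherwise we embed its function field in $\CC$ and consider the resulting complex torsor. It becomes trivial over a finite extension of the function field of the underlying variety. Take for $Y$ the normalization in this extension, and for $\Delta$ a divisor bounding the poles of the trivialization and of its inverse. These data spread out and give (1), and Proposition \ref{uniform}(1) gives (2), for almost all reductions of this complex torsor. These reductions include all $K$-points of a dense open subset of $T_0$. The induction ends after finitely many steps, so one constant $C$ serves for all of $T$.
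\end{proof}

The reduction $\shP$ of $\shG$ is a section
$$\psi:S_K\longrightarrow Z=\shG/P$$
of a bundle $\pi:Z\to S_K$ with fiber $X_K$. Every representation $V$ of $M$ defines a bundle $V_Z$. Let $V^\sigma$ be the base change of $V$ along the Frobenius automorphism $\sigma$ of $K$. From $\shP/U=F^*\shM$ we get
\begin{equation}\label{pullback}
\psi^*(V^\sigma)_Z=F^*V_S .
\end{equation}
The representations $V$ and $V^\sigma$ have the same weights. The associated bundles on $X_K$ and their Frobenius pull-backs have cohomology of the same dimensions, because $X$ and its torsor are defined over $\FF_p$.

\section{Proportionality in each degree}

\begin{theorem}\label{main}
Assume Situation \ref{situation}. For almost all reductions, all representations $V$ of $M$ over $K$ of size $\le k$ and all $i$ we have
\begin{equation}\label{perfect}
|\hb^i(S_K,V)-c\,\hb^i(X_K,V)|\le C\dim V\,\frac{k^n}{p}.
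\end{equation}
For every finite \'etale cover $S'\to S_K$ of degree $d$ we have
\begin{equation}\label{finite}
\Big|\frac{h^i(S',V)}d-c\,h^i(X_K,V)\Big|\le C\dim V\Big(k^{n-1}+\frac{k^n}p\Big).
\end{equation}
\end{theorem}

\begin{proof}
By Proposition \ref{uniform}(3) and (4), applied to $S$ and to $X$, it suffices to prove \eqref{perfect}.

Take $g:Y\to S_K$ and $\Delta$ from Proposition \ref{period}(1), and write $\Delta$ also for $g^*\Delta$. The trivialization of $g^*\shG$ turns $\psi$ into a rational map $\varphi$ from $Y$ to $X_K$. Replacing $Y$ by an alteration \cite{dJ}, we may assume that $Y$ is smooth, that $\varphi$ is a morphism, and that $g$ and $\varphi$ factor through fixed splitting covers of $S$ and $X$. Property (1) of Proposition \ref{period} is preserved. We have no control over $Y$, but it will enter the final estimate only through $\deg g$, which cancels. Put
$$V_1=g^*F^*V_S,\qquad V_2=\varphi^*(V^\sigma)_X .$$

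\emph{Step 1: $V_1$ and $V_2$ are $u\Delta$-close for an integer $u\le Ck$.}
By \eqref{pullback} they are associated with $V^\sigma$ and the $P$-torsors $g^*\shP$ and $\varphi^*G$. These torsors are identified at the generic point, by the definition of $\varphi$. As $Y$ is normal, it is enough to check the claim at the generic point of each prime divisor.

Embed the local ring of such a point in $\kappa[[t]]$, with $\kappa$ algebraically closed and $t$ a uniformizer, and let $v$ be the multiplicity of $\Delta$. Both torsors become trivial over $\kappa[[t]]$. Their identification is then an element $x\in P(\kappa((t)))$. By Proposition \ref{period}(1), $x$ and $x^{-1}$ act on $E$ with poles of order $\le v$. The Levi component $y$ of $x$ is its block diagonal part for the grading of $E$, so the same bound holds for $y^{\pm1}$.

Write $y=y_1\eta(t)y_2$ by the Cartan decomposition, with $y_1,y_2\in M(\kappa[[t]])$ and $\eta$ a cocharacter. Then $|\langle\mu,\eta\rangle|\le v$ for the weights $\mu$ of $E$. These span the space of weights, since $E$ is faithful. Hence $|\langle\mu,\eta\rangle|\le Ckv$ for all weights $\mu$ of $V$. Thus $y^{\pm1}$ acts on $V^\sigma$ with poles of order $\le Ckv$, as claimed.

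\emph{Step 2: an intersection estimate.}
We use additive notation for divisor classes. Consider the nef classes $A=g^*\O(1)$ and $B=pA+\varphi^*L$. Step 1 for $V=L$ shows that $p\,g^*L+CA-\varphi^*L$ is effective. So $CpA-B$ is $\QQ$-effective. Replacing one nef factor at a time, we obtain
\begin{equation}\label{intersection}
\Delta\cdot B^{n-1}\le C\,A\cdot B^{n-1}\le Cp^{n-1}A^n\le Cp^{n-1}\deg g .
\end{equation}

\emph{Step 3: comparison of the cohomology.}
The argument here resembles K\"uronya's continuity estimate for line bundles \cite{Kur}. Let $l\in\{1,2\}$ and $|j|\le uq+1$. By \eqref{ample}, the bundle $(F^{e*}V_l)(j\Delta)$ is filtered by line bundles $\shL$ such that both classes $CkqB\pm\shL$ are nef.

Choose a $\QQ$-divisor $B'$ with $B'-B$ ample, and an integer $s$ such that $sB'$ is very ample. We apply Fujita's vanishing theorem \cite{Fuj} to $\O_Y$ and $\omega_Y$, and use Serre duality. It shows that all these line bundles are confined, with respect to $sB'$, by $Ckq/s+a_0$, where $a_0$ does not depend on $q$. So Lemma \ref{size} gives, for $|j|\le uq$,
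$$h(\Delta,(F^{e*}V_l)(j\Delta))\le C\dim V\,(\Delta\cdot B'^{\,n-1})(Ckq+sa_0)^{n-1}.$$

Now apply Lemma \ref{close} in both directions to the $uq\Delta$-close bundles $F^{e*}V_1$ and $F^{e*}V_2$. Divide by $q^n$, let $q\to\infty$, and then let $B'\to B$. With \eqref{intersection} we get
\begin{equation}\label{compare}
\limsup_{e\to\infty}\frac{|h^i(Y,F^{e*}V_1)-h^i(Y,F^{e*}V_2)|}{q^n}\le C\dim V\,k^np^{n-1}\deg g .
\end{equation}

\emph{Step 4: the degree of $\varphi$.}
Take $V=L$ in \eqref{compare} and pass to Euler characteristics. Asymptotic Riemann--Roch gives
$$|p^n\deg(g)(L_S^n)-(\varphi^*L)^n|\le Cp^{n-1}\deg g .$$
By (c), $\varphi$ is therefore generically finite and surjective for large $p$, and
$$\deg\varphi=p^n\deg(g)\,\big(c+O(1/p)\big).$$
Proposition \ref{uniform}(4) now yields
$$\hb^i(Y,V_1)=p^n\deg(g)\,\hb^i(S_K,V),\qquad\hb^i(Y,V_2)=\deg(\varphi)\,\hb^i(X_K,V).$$
Divide \eqref{compare} by $p^n\deg g$. Since $\hb^i(X_K,V)\le Ck^n\dim V$ by Proposition \ref{uniform}(2), we obtain \eqref{perfect}.
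\end{proof}

\begin{corollary}\label{hk}
Suppose in addition that $L_S$ is ample, and let $0<i<n$. Then for all $q=p^e$
\begin{multline*}
\sum_{m\in\ZZ}\big|h^i(S_K,F^{e*}V\otimes L^m)-c\,h^i(X_K,F^{e*}V\otimes L^m)\big|\\
\le C\dim V\Big((kq)^n+\frac{(kq)^{n+1}}p\Big).
\end{multline*}
The same holds with $L$ replaced by a character of which $L$ is a positive power.
\end{corollary}

\begin{proof}
By Proposition \ref{uniform}(1) only the terms with $|m|\le Ckq$ can be nonzero. For these, $V^{[e]}\otimes L^m$ has size $\le Ckq$, and \eqref{finite} applies.
\end{proof}

\begin{remark}
Let $R=\bigoplus_{m\ge0}H^0(S_K,L^m)$ and $N=\bigoplus_{m\ge0}H^0(S_K,V\otimes L^m)$. For $0<i<n$ the sum $\sum_mh^i(S_K,F^{e*}V\otimes L^m)$ is the length of $H^{i+1}_{R_+}(F^{e*}N)$. This is a Hilbert--Kunz function in the local cohomological sense; compare \cite{Br13}. Corollary \ref{hk} computes it from the compact dual, degree by degree.
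\end{remark}

\section{The optimal linear bound}

Theorem \ref{main} estimates dimensions and does not by itself give vanishing. We now show that the vanishing thresholds defined in \eqref{nu} correspond as well.

\begin{theorem}\label{linear}
Assume Situation \ref{situation} and suppose that $L_S$ is ample. For almost all reductions, all nonzero representations $V$ of $M$ over $K$ of size $\le k$ and $1\le i\le n$ we have
$$-Ck\Big(\frac{\dim V}{p}\Big)^{1/n}\le\nu_i(S_K,V)-\nu_i(X_K,V)\le\frac{Ck}{p}.$$
\end{theorem}

\begin{proof}
On both varieties $F^{e*}V$ is confined by $Ckq$ with respect to $L$, so $\nu_i\le Ck$. If \eqref{nu} held for some $\nu<-Ck$, then for large $q$ the bundle $F^{e*}V\otimes L^m$ would have no cohomology for more than $n$ values of $m$. This is impossible, since its Euler characteristic is a polynomial of degree $n$ in $m$. So we only need to consider $\nu$ with $|\nu|\le Ck$. The numbers $\gamma,\gamma_1,\ldots$ below are nonnegative and may depend on everything except $e$ and $m$.

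\emph{The upper bound.} Suppose that \eqref{nu} holds on $X_K$ with $\nu$ and $\gamma$. We use a resolution argument of the kind used by Arapura \cite{Ara}. For large $b_0$ the bundle $L_Z\otimes\pi^*L^{b_0}$ is ample on $Z$. Choose a resolution
$$\cdots\to\shR_1\to\shR_0\to\psi_*\O_{S_K}\to0$$
by finite sums of its nonpositive powers. The summands of $\shR_0,\ldots,\shR_{2n}$ have the form $L_Z^{-a}\otimes\pi^*L^{-b}$ with $0\le a,b\le\gamma_1$.

For $e\ge1$ put $m'=\lceil\nu q/p+\gamma+\gamma_1\rceil$ and $V'=(V^{[e-1]})^\sigma\otimes L^{m'}$. By flat base change,
$$R^l\pi_*(V'\otimes L^{-a})_Z=(N^{l,a})_\shG,\qquad N^{l,a}=H^l(X_K,V'\otimes L^{-a}).$$
By assumption $N^{l,a}=0$ for $l\ge i$. By the strong linkage principle \cite[II.6.13]{Jan}, the weights in the cohomology of the line bundle of weight $\mu$ on the full flag variety have norm at most $|\mu|+C$. Computing $N^{l,a}$ on the full flag variety, we see that it has size $\le Ckq/p+\gamma_2$.

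Proposition \ref{period}(2) shows that $(N^{l,a})_\shG\otimes L^{t-b}$ has no higher cohomology for $t\ge Ckq/p+\gamma_3$. For these $t$ the Leray spectral sequence gives
$$H^j(Z,V'_Z\otimes\pi^*L^t\otimes\shR_l)=0\qquad(j\ge i,\ l\le2n).$$
Since $\dim Z=2n$, the resolution and \eqref{pullback} give
$$H^j(S_K,F^{e*}V\otimes L^{pm'+t})=0\qquad(j\ge i).$$
Thus \eqref{nu} holds on $S_K$ with the coefficient $\nu+Ck/p$.

\emph{The lower bound.} Suppose that \eqref{nu} holds on $S_K$ with $\nu$ and $\gamma$. Let $q\ge p$, put $m_0=\lceil\nu q+\gamma\rceil$, and write
$$H^j_m=H^j(X_K,F^{e*}V\otimes L^m).$$
For $j\ge i$ and $m\ge m_0$ we have $\dim H^j_m\le C\dim V\,(kq)^n/p$. Indeed, this follows from \eqref{finite} if $m\le Ckq$, and the group vanishes otherwise. Since $L_X$ is very ample, $h^0(X_K,L^t)>t^n/n!$. So for
$$t=\big\lceil Ckq(\dim V/p)^{1/n}\big\rceil$$
the space $Q=H^0(X_K,L^t)$ has larger dimension than each of these $H^j_m$.

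We claim that for each such $j$ and $m$ there is a nonzero $f\in Q$ with $f^2H^j_m=0$. The argument is borrowed from the theory of locally linearly dependent operators \cite{BS}. Choose $x\in H^j_m$ such that $Qx\subseteq H^j_{m+t}$ has maximal dimension, with basis $f_1x,\ldots,f_rx$. Choose $f\ne0$ with $fx=0$. Suppose $fy\notin Qx$ for some $y\in H^j_m$. Then for general $\epsilon\in K$ the elements
$$f_1(x+\epsilon y),\ \ldots,\ f_r(x+\epsilon y),\ f(x+\epsilon y)=\epsilon fy$$
are linearly independent, contradicting maximality. So $fH^j_m\subseteq Qx$, and $f^2H^j_m\subseteq Qfx=0$.

The group $G$ acts on all these spaces, so every translate of $f^2$ annihilates $H^j_m$ too. Finitely many translates have no common zero on $X_K$. Their Koszul complex is exact. It shows that the translates map a sum of copies of $H^j_m$ onto $H^j_{m+2t}$, provided that $H^{j+l}_{m-2tl}=0$ for $1\le l\le n-j$. In that case $H^j_{m+2t}=0$. Descending induction on $j$ now gives $H^j_m=0$ for all $j\ge i$ and $m\ge m_0+Ct$. Thus \eqref{nu} holds on $X_K$ with the coefficient $\nu+Ck(\dim V/p)^{1/n}$.
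\end{proof}

\begin{example}\label{ball}
Let $S$ be the quotient of the ball by a torsion-free cocompact lattice in $SU(n,1)$, where $n\ge2$. Then $X=\PP^n$, and $L=L_0^{n+1}$ for the character $L_0$ corresponding to $\O_{\PP^n}(1)$. The constant $c$ is the top self-intersection number of $L_0$ on $S$. The representation $\fou$ gives the bundles $T_S$ and $\Omega_{\PP^n}$. Consider the sequence
$$0\to(F^{e*}\Omega_{\PP^n})(m)\to\O(m-q)^{n+1}\xrightarrow{x_0^q,\ldots,x_n^q}\O(m)\to0 .$$
Together with Theorem \ref{main} and Proposition \ref{uniform}(1) it gives, uniformly in $m$,
\begin{multline*}
h^1(S_K,F^{e*}T_S\otimes L_0^m)\\
=c\,\dim\big(K[x_0,\ldots,x_n]/(x_0^q,\ldots,x_n^q)\big)_m+O(q^{n-1}+q^n/p).
\end{multline*}
By Corollary \ref{hk} the sum over all $m$ is $cq^{n+1}+O(q^n+q^{n+1}/p)$. So the normalized Hilbert--Kunz function of this module tends to $c$ for $p\to\infty$, uniformly in $e\ge1$.

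On $\PP^n$ the first cohomology ends in degree $m=(n+1)(q-1)$, the top cohomology ends in degree $m=q-n-1$ for $q>n$, and there is no cohomology in between. Measured with $L=\omega_S$, Theorem \ref{linear} gives
$$\lim_{p\to\infty}\nu_1(S_K,T_S)=1,\qquad\lim_{p\to\infty}\nu_n(S_K,T_S)=\frac1{n+1}.$$
The slope argument of \cite[Proposition 1.1]{Br05} gives for the top cohomology the coefficient $-\bar\mu_{\min}(T_S)/(L_S^n)$, which is at least $1/n$. It is therefore not optimal for large $p$.
\end{example}

\section{Torsion in coherent cohomology}

Lift a reduction to $\Lambda\to W=W(K)$. A finite \'etale cover $S'$ of $S_K$ lifts uniquely to a finite \'etale cover $S'_W$ of $S_W$. Let $V$ be a representation of $M$ on a finite free $W$-module. For $Y=S'$ or $Y=X$ put
$$\tau^i(Y,V)=\dim_K\{x\in H^i(Y_W,V):px=0\}.$$

\begin{theorem}\label{torsion}
Assume Situation \ref{situation}. For almost all reductions, all $V$ of size $\le k$, all covers $S'$ of degree $d$ and all $i$ we have
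$$\Big|\frac{\tau^i(S',V)}d-c\,\tau^i(X,V)\Big|\le C\rk V\Big(k^{n-1}+\frac{k^n}p\Big).$$
\end{theorem}

\begin{proof}
Let $K_0=W[1/p]$. Over $K_0$ the cover and the representation are defined over a finitely generated subring containing the image of $\Lambda$. After localizing this ring, the dimensions of the cohomology groups are constant on its spectrum. It has reductions of arbitrarily large characteristic, and \eqref{finite} holds for all of them. Hence \eqref{finite} holds over $K_0$ without the term $k^n/p$.

On both $S'$ and $X$ the universal coefficient theorem gives
\begin{equation}\label{uct}
h^i(Y_K,V)-h^i(Y_{K_0},V)=\tau^i(Y,V)+\tau^{i+1}(Y,V),
\end{equation}
and $\tau^0=0$. The statement follows by induction on $i$.
\end{proof}

Choose a Borel subgroup $B\subseteq P$ corresponding to the negative roots. Let $\rho$ be half the sum of the $\ell$ positive roots, and let $\shL(\lambda)$ be the line bundle of weight $\lambda$ on $G/B$. For an $M$-dominant weight $\lambda$ let $V_\lambda$ be the induced $M$-module over $W$. By Kempf's vanishing theorem, $H^i(X,V_\lambda)=H^i(G/B,\shL(\lambda))$.

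\begin{corollary}\label{bigtorsion}
Assume Situation \ref{situation} and suppose that $X$ is not a product of projective lines. For almost all reductions there is an $M$-dominant weight $\lambda$ with $|\lambda|\le Cp$ such that
$$\tau^2(S',V_\lambda)\ge dp^\ell/C$$
for every finite \'etale cover $S'\to S_K$ of degree $d$.
\end{corollary}

\begin{proof}
By assumption there are a simple root $\alpha$ which is not a root of $M$ and a simple root $\beta$ with $a=-\langle\alpha,\beta^\vee\rangle\ge1$. Let $p>10$ and put
$$m=\lfloor p/5\rfloor,\qquad\lambda=2m\rho-p\alpha .$$
This weight is $M$-dominant but not dominant. The pairings of $\lambda+\rho$ with the two positive coroots $\alpha^\vee$ and $\beta^\vee+a\alpha^\vee$ are
$$2m+1-2p<0\qquad\text{and}\qquad(2m+1)(1+a)-pa<0 .$$
By Bott's theorem $H^1(G/B,\shL(\lambda))$ vanishes in characteristic zero. The group $H^0$ vanishes in every characteristic. So \eqref{uct} gives $\tau^2(X,V_\lambda)=h^1(X_K,V_\lambda)$.

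To estimate this number we work over $K$ and may assume that $G$ is simply connected. There is a nonzero class $\eta\in H^1(\shL(-\alpha))$ by \cite[II.5.4]{Jan}. By the theorem of Andersen and Haboush (\cite{Hab}, \cite[II.3.19]{Jan}), the bundle $F_*\shL((p-1)\rho)$ is trivial. Hence $s\cdot F^*\eta\ne0$ for every nonzero section $s$ of $\shL((p-1)\rho)$. Every nonzero section of $\shL(2m\rho)$ divides such an $s$. So multiplication by $F^*\eta$ embeds $H^0(\shL(2m\rho))$ in $H^1(\shL(\lambda))$, and
$$\tau^2(X,V_\lambda)\ge(2m+1)^\ell .$$

By Weyl's formula $\rk V_\lambda\le Cp^{\ell-n}$, and $V_\lambda$ has size $\le Cp$. The error term in Theorem \ref{torsion} is therefore at most $Cp^{\ell-1}$, and the claim follows for large $p$.
\end{proof}

\begin{remark}
The order of magnitude in Corollary \ref{bigtorsion} cannot be improved. By Proposition \ref{uniform}(2), the whole cohomology of $V_\lambda$ on $S'$ has dimension at most $Cdp^\ell$. Thus a fixed positive proportion of it fails to lift to characteristic zero, uniformly in $p$ and in the cover.
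\end{remark}

\end{document}
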